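\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\ensuremath{(\mathrm{i})}}
\newcommand{\two}{\ensuremath{(\mathrm{ii})}}
\newcommand{\three}{\ensuremath{(\mathrm{iii})}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
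\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ch}{ch}

\title[Boundedness of divisorial crepant resolutions]{Boundedness of divisorial crepant resolutions\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reid's recipe for a consistent dimer model marks the compact divisors of a toric crepant resolution with vertices of a quiver. By a theorem of Scott, only finitely many such resolutions have a given positive number of compact divisors. We prove a finiteness theorem of this kind in every dimension and without any torus action. The isolated singularities of dimension $n$ with a crepant resolution whose exceptional locus consists of $r$ prime divisors supporting an ample divisor are bounded in terms of $n$ and $r$. This covers all projective crepant resolutions of $\QQ$-factorial isolated singularities, and nothing is assumed about the singularities of the divisors. Our main tool is a construction of uniformly plt blow-ups from a smooth crepant model.
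\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The surface singularities that admit a crepant resolution are the quotients $\CC^2/G$ by finite subgroups $G\subset\SL(2,\CC)$. The McKay correspondence matches the exceptional curves with the nontrivial irreducible representations of $G$, and the ADE classification shows that at most three singularities have a given number $r$ of exceptional curves.

In dimension three, both statements have counterparts for a Gorenstein affine toric variety. Such a variety is defined by a lattice polygon, and a consistent dimer model provides a quiver with relations that is derived equivalent to a crepant resolution \cite{Broomhead,IU}. Craw--Heuberger--Tapia Amador~\cite{CHT}, extending a recipe of Reid~\cite{Reid97}, mark each of the $r$ interior lattice points, and hence each compact exceptional divisor, with vertices of this quiver. They observe that the divisors can be more complicated than those on a $G$-Hilbert scheme. Nevertheless, the number $r$ controls the whole picture once it is positive. Scott's inequality~\cite{Scott} shows that the quiver has at most $4r+5$ vertices, so only finitely many polygons occur. Hensley~\cite{Hensley} and Lagarias--Ziegler~\cite{LZ} proved the corresponding finiteness for lattice polytopes of any dimension.

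We ask whether the number of exceptional divisors still controls a crepant resolution when there is no group, torus or quiver to work with. The question is already substantial for $r=1$. Every Fano manifold is the exceptional divisor of a crepant resolution, namely the total space of its canonical bundle, so a positive answer contains the boundedness theorem of Koll\'ar--Miyaoka--Mori~\cite{KMM}. For threefolds, the case $r=1$ was studied by Reid~\cite{Reid80,Reid94} and Gross~\cite{Gross}. There $r$ is also the rank of a five-dimensional superconformal field theory, and classification for small $r$ is an active subject \cite{JKKV,Wang}.

To state our main result, let $x\in X$ be an isolated singularity over $\CC$, and let $f\colon Y\to X$ be a projective crepant resolution with exceptional prime divisors $D_1,\dots,D_r$. We call $f$ \emph{divisorial} if some integer combination of the $D_i$ is $f$-ample. This is automatic when $X$ is $\QQ$-factorial. Write $\cS(n,r)$ for the class of divisorial crepant resolutions of $n$-dimensional isolated singularities with $r$ exceptional prime divisors.

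\begin{theorem}[Boundedness of crepant resolutions]
\label{thm:main}
For $n\geq2$ and $r\geq1$ there are a real number $c>0$ and an integer $M\geq 2$ such that the following hold as $f\colon Y\to X$ varies in $\cS(n,r)$.
\begin{enumerate}
\item[\one] The local volume satisfies $\hvol(x,X)\geq c$. In particular, the multiplicity, the embedding dimension and the order of the local fundamental group of $x\in X$ are bounded.
\item[\two] There is an exceptional divisor $W>0$, with $-W$ very ample over $X$, such that the projective schemes $MW$ polarised by $-W$ form a bounded family. The scheme $MW$ determines the germ $x\in X$ up to analytic isomorphism.
\item[\three] The fibres $f^{-1}(x)$ have finitely many homeomorphism types. The intersection numbers of the $D_i$ with monomials in the divisors $D_j$ and the Chern classes of $Y$ take finitely many values.
\end{enumerate}
\end{theorem}

Birkar's boundedness theorem for singular Fano varieties~\cite{Birkar21} cannot be applied to the exceptional divisor. Even for $r=1$, this divisor may be non-normal or have non-rational singularities, and Gorenstein Fano varieties of that kind are unbounded already in dimension two \cite{Reid94}. Instead we find a different divisor over $x$ that is a log Fano variety with uniformly mild singularities. The following statement does this, and it does not need the singularity to be isolated.

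\begin{theorem}[Uniformly plt blow-ups]
\label{thm:descent}
For $n\geq2$ and $t>0$ there is $\delta>0$ with the following property. Let $f\colon Y\to X$ be a projective crepant resolution of an $n$-dimensional singularity $x\in X$. Suppose that $W$ is an effective exceptional divisor with integer coefficients such that $-W$ is $f$-ample and $(Y,tW)$ is log canonical. Then $x\in X$ has a $\delta$-plt blow-up.
\end{theorem}

Every klt singularity has a plt blow-up; the difficulty is to make $\delta$ uniform. Birkar's theorem on complements~\cite{Birkar19} gives a Calabi--Yau boundary of bounded index on $Y$, but this may have log canonical centres scattered over the whole fibre. We arrange for the boundary to contain a fixed multiple of a general ample divisor, and then remove that multiple. The resulting pair is log Fano, so it has a single minimal centre $Z$, and all of its log canonical places can be seen at the generic point of $Z$. There $Y$ is smooth, and a truncation argument selects one place of bounded complexity. The bound on lengths of extremal rays then converts this local choice into a global one.

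The passage from a $\delta$-plt blow-up to boundedness is due to Han--Liu--Moraga~\cite{HLM} and Han--Liu--Qi~\cite{HLQ}, and it rests on \cite{Birkar21}; thus we do not obtain an independent proof of \cite{KMM}. The use of bounded complements and truncation to study valuations follows Xu~\cite{Xu20} and \cite{HLQ}. In \cite{HLQ,Zhuang,XZ24} a lower bound on the local volume is the hypothesis from which boundedness is derived, whereas our task is to prove such a bound. Liu~\cite{Liu} uses crepant divisors to bound local volumes of threefolds from above.

Returning to the McKay correspondence, we obtain a qualitative form of Scott's bound on the number of vertices.

\begin{corollary}[Bounding the McKay quiver]
\label{cor:McKay}
Let $f\colon Y\to X$ lie in $\cS(n,r)$ with $X$ affine, and let $T$ be a tilting bundle on $Y$. The number of simple $\End(T)$-modules supported at $x$ is bounded in terms of $n$ and $r$.
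\end{corollary}

Theorem~\ref{thm:main} does not cover every crepant resolution. Our method does not treat non-divisorial resolutions, and for non-isolated singularities it needs one further numerical bound (see Remark~\ref{rem:nonisolated}). We formulate what we expect in general in Section~\ref{sec:open}.

\section{Background}

\subsection{Singularities and plt blow-ups}
We work over $\CC$ and use the terminology of \cite{KM}. A \emph{singularity} $x\in X$ is a closed point of a normal affine variety, and we shrink $X$ around $x$ whenever convenient. A \emph{crepant resolution} is a projective birational morphism $f\colon Y\to X$ with $Y$ smooth, $K_X$ being $\QQ$-Cartier and $K_Y=f^*K_X$. In this case $X$ is canonical, and $f$ is an isomorphism over the smooth locus of $X$. Ampleness, nefness and numerical equivalence $\equiv$ are understood over $X$ unless stated otherwise.

Write $A_{X,B}(E)$ for the log discrepancy of a prime divisor $E$ over $X$ with respect to a pair $(X,B)$, omitting $B$ if it is zero. If $(X,B)$ is log canonical (lc) and $A_{X,B}(E)=0$, then $E$ is an \emph{lc place} and its centre is an \emph{lc centre}.

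Suppose that $X$ is klt and that $E$ is an lc place of an lc pair $(X,B)$. By \cite[Corollaries~1.4.3 and~1.3.2]{BCHM}, applied to $(X,(1-\varepsilon)B)$, there is a projective birational morphism $h\colon X_E\to X$ from a normal variety on which $E$ is a divisor, such that no other divisor is exceptional and $-E$ is $\QQ$-Cartier and $h$-ample. We call it the \emph{extraction} of $E$. It is of Fano type over $X$, it equals $\Proj\bigoplus_{j\geq0}h_*\cO(-jE)$, and it is the identity if $E$ lies on $X$. Writing $B'$ for the strict transform of $B$ with $E$ omitted, we have
\begin{equation}
\label{eqn:extraction}
K_{X_E}+E=h^*K_X+A_X(E)E,\qquad K_{X_E}+E+B'=h^*(K_X+B).
\end{equation}
The divisor $B'$ is effective and $\QQ$-Cartier, so for every prime divisor $P$ over $X$,
\begin{equation}
\label{eqn:compare}
A_{X_E,E}(P)\geq A_{X,B}(P).
\end{equation}

\begin{definition}
The extraction of $E$ is a \emph{plt blow-up} if $(X_E,E)$ is plt. It is a \emph{$\delta$-plt blow-up of $x\in X$} if $E$ has centre $x$ and $A_{X_E,E}(P)>\delta$ for every $P$ exceptional over $X_E$.
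\end{definition}

We need the standard tie-breaking construction (compare \cite[Lemma~1]{Xu14}).

\begin{lemma}
\label{lem:tiebreak}
Let $\fa$ be an ideal sheaf on a smooth variety $V$ whose zero set $Z$ is irreducible of codimension at least two. After shrinking $V$ around the generic point of $Z$, there is a plt blow-up whose divisor has centre $Z$ and computes $\lct(\fa)$.
\end{lemma}
\begin{proof}
Take a projective log resolution $\pi$ of $\fa$ that is an isomorphism outside $Z$, and shrink $V$ so that it is affine and all exceptional divisors $E_i$ dominate $Z$. Choose positive integers $b_i$ such that $-\sum b_iE_i$ is $\pi$-very ample and the ratios $A_V(E_i)/b_i$ are distinct, and put $\fb=\pi_*\cO(-\sum b_iE_i)$. Among the $E_i$ that compute $\lambda=\lct(\fa)$, let $E$ have the least ratio, say $\mu$. For small $\varepsilon>0$, the pair $(V,\fa^{(1-\varepsilon)\lambda}\fb^{\varepsilon\mu})$ is lc with $E$ as its only lc place. Replace the ideals by averages of general members and apply \eqref{eqn:compare}.
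\end{proof}

\subsection{Local volumes}
The \emph{local volume} of an $n$-dimensional klt singularity, introduced by Li~\cite{Li}, is
\[
\hvol(x,X)=\inf_v A_X(v)^n\vol(v),\qquad
\vol(v)=\lim_{j\to\infty}\frac{\dim_\CC\cO_{X,x}/\{\varphi\mid v(\varphi)\geq j\}}{j^n/n!},
\]
where $v$ runs over the real valuations centred at $x$ of finite log discrepancy.

\begin{theorem}[{Han--Liu--Qi~\cite[Theorem~1.5]{HLQ}}]
\label{thm:HLQ}
For $n\geq2$ and $\delta>0$ there is $c>0$ such that every $n$-dimensional canonical singularity with a $\delta$-plt blow-up has local volume at least $c$.
\end{theorem}

\begin{theorem}[{Xu--Zhuang~\cite[Theorem~1.3]{XZ24}, \cite[Corollary~1.4]{XZ21}}]
\label{thm:XZ}
If $x\in X$ is klt of dimension $n$ and $\hvol(x,X)\geq c>0$, then its embedding dimension, its multiplicity and the order of its local fundamental group are bounded in terms of $n$ and $c$.
\end{theorem}

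\subsection{Complements}
We use the following case of Birkar's theorem.

\begin{theorem}[{Birkar~\cite[Theorem~1.8]{Birkar19}}]
\label{thm:complement}
For positive integers $n$ and $I$ there is a multiple $N$ of $I$ with the following property. Let $x\in X$ be a klt singularity of dimension $n$, and let $(X,\Delta)$ be klt with $I\Delta$ integral. Let $E_0$ be a prime divisor that computes $\lct(X,\Delta;\m_x)$. Then near $x$ there is $B\geq\Delta$ such that $(X,B)$ is lc, $N(K_X+B)\sim0$, and $E_0$ is an lc place of $(X,B)$.
\end{theorem}

To see that the cited theorem applies, note that $E_0$ is an lc place of an lc pair whose boundary contains $\Delta$. Its extraction $X'$ is of Fano type over $X$, the pair $(X',E_0+\Delta')$ is lc, and $-(K_{X'}+E_0+\Delta')\equiv-A_{X,\Delta}(E_0)E_0$ is ample. Birkar's theorem gives an $N$-complement over $x$ that contains $E_0+\Delta'$, and $B$ is its image in $X$.

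\subsection{Log canonical pairs}
We collect the remaining tools in one statement.

\begin{theorem}[{see Fujino~\cite[Theorems~1.1, 9.1 and~11.1]{Fujino11}}]
\label{thm:lc}
Let $(V,B)$ be an lc pair of dimension $n$, and let $p\colon V\to X$ be projective.
\begin{enumerate}
\item[\one] The cone $\overline{NE}(V/X)$ is generated by its $(K_V+B)$-nonnegative part and its $(K_V+B)$-negative extremal rays. Each such ray contains a curve $C$ with $0<-(K_V+B)\cdot C\leq2n$, and there are finitely many if $-(K_V+B)$ is ample.
\item[\two] There are finitely many lc centres, and the intersection of two is a union of lc centres.
\item[\three] If $-(K_V+B)$ is ample and $\mathcal I$ is the ideal of a reduced union of lc centres, then $R^1p_*\mathcal I=0$.
\end{enumerate}
\end{theorem}

Finally, Koll\'ar's effective base point free theorem \cite{Kollar}, in its relative form \cite{Fujino09}, gives an integer $a=a(n)$ such that $aL$ is globally generated for every ample Cartier divisor $L$ on an $n$-dimensional crepant resolution. By Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity, we may enlarge $a$ so that $aL$ is very ample.

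\section{Uniformly plt blow-ups}
This section proves Theorem~\ref{thm:descent}. We first work at the generic point of an lc centre on a smooth variety, and then globalise.

\subsection{Truncation}
Let $\m$ be the maximal ideal of $\CC[[z_1,\dots,z_k]]$, and write $\mld$ for the minimal log discrepancy at the closed point. The next lemma is a known consequence of the work of de Fernex--Ein--Musta\c t\u a~\cite{dFEM10,dFEM11}; compare \cite{MN,Kawakita}. We recall the argument.

\begin{lemma}
\label{lem:truncate}
For positive integers $k$ and $N$ there is $q$ such that every ideal $\fa\subset\CC[[z_1,\dots,z_k]]$ with $\mld(\fa^{1/N})=0$ satisfies $\lct(\fa+\m^q)=1/N$.
\end{lemma}
\begin{proof}
The inequality $\geq$ always holds. If the lemma fails, there are ideals $\fa_i$ with $\mld(\fa_i^{1/N})=0$ such that $(\fa_i+\m^i)^{1/N}$ is klt. Let $\fa_\infty\subset K[[z_1,\dots,z_k]]$ be a generic limit of this sequence. It has the following two properties \cite[Section~3]{Kawakita}:
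\begin{enumerate}
\item for each $j$, we have $\mld((\fa_\infty+\m^j)^{1/N})=\mld((\fa_i+\m^j)^{1/N})$ for infinitely many $i$;
\item if $\fa_\infty^{1/N}\m^\varepsilon$ is lc, then so is $\fa_i^{1/N}\m^\varepsilon$ for infinitely many $i$.
\end{enumerate}
By (1), every truncation $(\fa_\infty+\m^j)^{1/N}$ is klt. Hence $\fa_\infty\neq0$, and every divisor centred at the closed point has positive log discrepancy with respect to $\fa_\infty^{1/N}$. A log resolution shows that $\fa_\infty^{1/N}\m^\varepsilon$ is lc for some $\varepsilon>0$. Now (2) contradicts $\mld(\fa_i^{1/N})=0$.
\end{proof}

\subsection{A bounded lc place}
Since an lc centre need not be a point, we have to allow residue fields that are not algebraically closed.

\begin{lemma}
\label{lem:family}
For $k\geq2$ and $q\geq1$ there is a positive integer $\ell$ with the following property. Let $K\supseteq\CC$ be a field, let $\m=(z_1,\dots,z_k)\subset K[z_1,\dots,z_k]$, and let $\fa$ be an ideal with $\m^q\subseteq\fa\subseteq\m$. Then there is a plt blow-up of $\mathbb A^k_K$ centred at the origin whose divisor $E$ computes $\lct(\fa)$, has log discrepancy at most $\ell$, and is such that $\ell E$ is Cartier.
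\end{lemma}
\begin{proof}
Each $\fa$ is a $K$-point of the Hilbert scheme $\mathcal H$ of nonempty subschemes of $\Spec\CC[z]/\m^q$, which is of finite type over $\CC$. By Noetherian induction, it suffices to find for each closed subvariety $S\subseteq\mathcal H$ an integer that works for all field-valued points of some dense open subset of $S$. We then take a common multiple of finitely many integers.

Shrink $S$ so that it is smooth, and apply Lemma~\ref{lem:tiebreak} to the universal ideal $\fa_S$ on $\mathbb A^k\times S$, whose zero set is $\{0\}\times S$. After shrinking $S$, we obtain a plt blow-up $V\to\mathbb A^k\times S$ whose divisor $E$ has centre $\{0\}\times S$ and computes $\lct(\fa_S)$. Choose $\ell\geq A_{\mathbb A^k\times S}(E)$ such that $\ell E$ is Cartier. Shrink $S$ again so that $V$ and $E$ are flat over $S$ with geometrically normal fibres, and so that some log resolution of $(V,E)$ and $\fa_S$ restricts to a log resolution on every fibre, with all strata smooth over $S$.

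For a point $\Spec K\to S$, the divisor $E_K$ on $V_K$ is normal. It is connected by Zariski's main theorem, so it is prime. The divisor $-\ell E_K$ is Cartier and relatively ample. The fibrewise log resolution shows that $(V_K,E_K)$ is plt, that $E_K$ has the same log discrepancy as $E$, and that it computes the threshold.
\end{proof}

\begin{proposition}
\label{prop:local}
For positive integers $n$ and $N$ there is a positive integer $\ell$ with the following property. Let $Y$ be a smooth quasi-projective variety of dimension $n$, let $(Y,B)$ be lc with $NB$ integral, and let $Z$ be an lc centre with generic point $\eta$. Then there is an lc place $E$ of $(Y,B)$ with centre $Z$ such that
\begin{enumerate}
\item[\one] $A_Y(E)\leq\ell$; and
\item[\two] $A_{Y_E,E}(P)\geq1/\ell$ for every prime divisor $P\neq E$ whose centre on $Y$ contains $\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
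If $Z$ is a divisor, take $E=Z$; then \two\ is vacuous. Otherwise let $k\geq2$ be its codimension, let $K$ be its function field, and choose a $\CC$-algebra isomorphism $\widehat\cO_{Y,\eta}\cong K[[z_1,\dots,z_k]]$. Let $\varphi$ be a local equation of $NB$. Since $Z$ is an lc centre, $\mld((\varphi)^{1/N})=0$. The algebraic closure of $K$ is isomorphic to $\CC$ as a field, and thresholds and minimal log discrepancies are unchanged by this field extension. Lemma~\ref{lem:truncate} therefore shows that $\fa=(\varphi)+\m^q$ has threshold $1/N$, where $q$ depends only on $k$ and $N$.

Apply Lemma~\ref{lem:family} to $\fa$. The resulting plt blow-up is the blow-up of an $\m$-primary ideal, which we may regard as an ideal of $\cO_{Y,\eta}$. The blow-ups of this ideal over $K[z]_\m$ and over $\cO_{Y,\eta}$ become isomorphic after base change to the common completion. The completion maps are regular and do not change the closed fibre, so they preserve normality, log discrepancies and Cartier indices. We obtain a plt blow-up of $\Spec\cO_{Y,\eta}$ whose divisor $E$ computes $\lct(\fa)$, with $A_Y(E)\leq\ell$ and $\ell E$ Cartier. We take one $\ell$ that works for all $k\leq n$.

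We have $\ord_E(\varphi)\geq\ord_E(\fa)=NA_Y(E)$. Since $(Y,B)$ is lc, it follows that $E$ is an lc place. Thus the extraction $Y_E\to Y$ exists, and by its description as a $\Proj$ it restricts over $\Spec\cO_{Y,\eta}$ to our plt blow-up. There $\ell(K_{Y_E}+E)$ is Cartier by \eqref{eqn:extraction}, so the log discrepancies in \two\ are positive multiples of $1/\ell$.
\end{proof}

\subsection{A log Fano boundary with one minimal centre}
Proposition~\ref{prop:local} says nothing about divisors whose centres miss $\eta$. The next result produces a boundary for which no lc place is of that kind.

\begin{proposition}
\label{prop:boundary}
In the situation of Theorem~\ref{thm:descent}, there are positive integers $I$ and $N$ depending only on $n$ and $t$, an ample Cartier divisor $L$ and an lc pair $(Y,B)$ such that, after shrinking $X$:
\begin{enumerate}
\item[\one] $NB$ is integral and $K_Y+B\equiv-\frac1IL$; and
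\item[\two] there is an lc centre $Z\subseteq f^{-1}(x)$ that is contained in every lc centre of $(Y,B)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $L=-aW$ with $a=a(n)$, so that $L$ is very ample, and fix an integer $I\geq2$ with $a/I<t$. Then $(Y,\frac aIW)$ is klt. Fix a log resolution of $W$ and $\m_x\cO_Y$. Choose $G\in|L|$ whose pullback to this resolution is smooth and transverse to all strata. The divisor $aW+G$ is principal, so $\Delta=\frac1If_*G$ is $\QQ$-Cartier and
\[
f^*\Delta=\tfrac1I(aW+G).
\]
In particular, $(X,\Delta)$ is klt. Let $E_0$ be a divisor on the chosen log resolution that computes $\lct(X,\Delta;\m_x)$. Its centre on $Y$ lies in $f^{-1}(x)$, and $\ord_{E_0}(G)=0$ by the choice of $G$.

Theorem~\ref{thm:complement} gives $B_X\geq\Delta$ such that $(X,B_X)$ is lc with lc place $E_0$, and $N(K_X+B_X)\sim0$. Since $f$ is crepant, $(Y,f^*B_X)$ is lc and $Nf^*B_X$ is integral. Moreover $f^*B_X\geq f^*\Delta\geq\frac1IG$, so the divisor
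\[
B:=f^*B_X-\tfrac1IG
\]
is effective. The pair $(Y,B)$ is lc and satisfies \one. Since $\ord_{E_0}(G)=0$, the divisor $E_0$ is still an lc place.

Let $Z$ be minimal among the lc centres contained in the centre of $E_0$. Shrink $X$ so that every lc centre meets $f^{-1}(x)$, and let $Z'$ be any lc centre. By Theorem~\ref{thm:lc}\three, the map $\cO_X\to f_*\cO_{Z\cup Z'}$ is surjective, so $(Z\cup Z')\cap f^{-1}(x)$ is connected. Hence $Z$ meets $Z'$. Theorem~\ref{thm:lc}\two\ and the minimality of $Z$ give $Z\subseteq Z'$.
\end{proof}

\subsection{From the smooth model to the singularity}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Take $I,N,L,B$ and $Z$ from Proposition~\ref{prop:boundary}, and then $\ell$ and $E$ from Proposition~\ref{prop:local}. The integers $I,N,\ell$ depend only on $n$ and $t$. Write $g\colon Y'\to Y$ for the extraction of $E$, put $A=A_Y(E)\leq\ell$, and continue to write $L$ for $g^*L$. By \eqref{eqn:extraction},
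\begin{equation}
\label{eqn:classes}
K_{Y'}+E\equiv AE,\qquad K_{Y'}+E+B'\equiv-\tfrac1IL.
\end{equation}

We claim that $mL-E$ is ample for every rational $m>2n$. This holds for $m\gg0$, so it suffices to show that $2nL-E$ is nef. Apply Theorem~\ref{thm:lc}\one\ to the lc pair $(Y',B')$, for which $K_{Y'}+B'\equiv-E-\frac1IL$. On the part of $\overline{NE}(Y'/X)$ where this class is nonnegative, we have $-E\geq\frac1IL\geq0$, so $2nL-E\geq0$. Each remaining extremal ray contains a curve $C$ with
\[
0<\big(E+\tfrac1IL\big)\cdot C\leq2n.
\]
If $L\cdot C=0$, then $g$ contracts $C$ and hence $E\cdot C<0$, which is impossible. Since $L$ is Cartier and nef, we conclude that $L\cdot C\geq1$ and $E\cdot C\leq2n$. Thus $(2nL-E)\cdot C\geq0$, proving the claim.

Now set
\[
s=\frac1{8n\ell I},\qquad \Theta=E+(1-s)B'.
\]
By \eqref{eqn:classes},
\[
-(K_{Y'}+\Theta)\equiv sA\Big(\frac{1-s}{sAI}\,L-E\Big),
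\]
and this is ample because $(1-s)/(sAI)\geq4n$. For a prime divisor $P\neq E$ over $Y'$ we have
\[
A_{Y',\Theta}(P)=(1-s)A_{Y,B}(P)+sA_{Y',E}(P),
\]
where both terms are nonnegative. If $A_{Y,B}(P)>0$, then the first term is at least $1/(2N)$, because $Y$ is smooth and $NB$ is integral. Otherwise the centre of $P$ on $Y$ is an lc centre, so it contains $Z$, and Proposition~\ref{prop:local}\two\ shows that the second term is at least $s/\ell$. Therefore
\begin{equation}
\label{eqn:gap}
A_{Y',\Theta}(P)\geq\delta_1:=\min\Big\{\frac1{2N},\frac s\ell\Big\}\qquad\text{for all }P\neq E.
\end{equation}

Let $H$ be $1/j$ times a general member of $|-j(K_{Y'}+\Theta)|$, where $j\geq2$ is sufficiently divisible. Since $\delta_1\leq\frac12$, computing on a log resolution shows that \eqref{eqn:gap} also holds for $\Theta+H$. As $K_{Y'}+\Theta+H\sim_\QQ0$, the image $\Theta_X$ of $\Theta+H$ in $X$ defines a pair $(X,\Theta_X)$ with the same log discrepancies. Thus $E$ is an lc place of $(X,\Theta_X)$ with centre $x$, and every other divisor has log discrepancy at least $\delta_1$. By \eqref{eqn:compare}, the extraction $X_E\to X$ is a $\delta$-plt blow-up for $\delta=\delta_1/2$.
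\end{proof}

\section{Boundedness of crepant resolutions}

\subsection{A bounded polarisation}
To apply Theorem~\ref{thm:descent}, we need an ample combination of the exceptional divisors with bounded coefficients. This is the only place where we use the number $r$.

\begin{lemma}
\label{lem:polarisation}
For positive integers $n,r,N$ there is an integer $w$ with the following property. Let $f\colon Y\to X$ be an $n$-dimensional crepant resolution with exceptional prime divisors $D_1,\dots,D_r$, some integer combination of which is ample. Suppose that $(X,B)$ is an lc pair with $f^*B\geq\frac1N\sum D_i$. Then there is $W=\sum w_iD_i$ with integers $1\leq w_i\leq w$ such that $-W$ is ample.
\end{lemma}
\begin{proof}
Let $-W_0$ be an ample combination of the $D_i$. All coefficients of $W_0$ are positive by the negativity lemma \cite[Lemma~3.39]{KM}. Theorem~\ref{thm:lc}\one\ for the klt pair $(Y,\varepsilon W_0)$ shows that $\overline{NE}(Y/X)$ is generated by finitely many extremal rays, each containing a curve. In each ray $R$, choose a curve $C_R$ of least degree with respect to $-W_0$.

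The pairs $(Y,\frac1ND_i)$ and $(Y,f^*B-\frac1ND_i)$ are lc, with log canonical divisors numerically equivalent to $\frac1ND_i$ and $-\frac1ND_i$. If $D_i\cdot R\neq0$, then one of these is negative on $R$, so some curve $C$ in $R$ satisfies $|D_i\cdot C|\leq2nN$. The same inequality then holds for $C_R$. Thus all the vectors
\[
\sigma_R=(D_1\cdot C_R,\dots,D_r\cdot C_R)
\]
lie in the finite set $\Sigma=\ZZ^r\cap[-2nN,2nN]^r$.

For each subset of $\Sigma$ on which some integral linear form is strictly negative, fix one such form. Let $w$ bound the absolute values of the coefficients of these finitely many forms. The divisor $W_0$ shows that $\{\sigma_R\}$ is such a subset. If $(w_1,\dots,w_r)$ is the form chosen for it, then $-\sum w_iD_i$ is ample by Kleiman's criterion, and each $w_i$ is positive by the negativity lemma.
\end{proof}

\subsection{Proof of the main theorem}
Let $f\colon Y\to X$ lie in $\cS(n,r)$. Below, \emph{bounded} means bounded in terms of $n$ and $r$.

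\begin{proof}[Proof of Theorem~\ref{thm:main}\one]
Theorem~\ref{thm:complement} with $\Delta=0$ gives $N=N(n)$ and an lc pair $(X,B)$ with $N(K_X+B)\sim0$ that has an lc place centred at $x$. In particular, $B$ passes through $x$. The singularity is isolated, so every $D_i$ maps to $x$ and has positive coefficient in $f^*B$. Since $Nf^*B$ is integral, we get $f^*B\geq\frac1N\sum D_i$.

Let $W$ and $w$ be as in Lemma~\ref{lem:polarisation}. Then $\frac1{Nw}W\leq f^*B$, so $(Y,\frac1{Nw}W)$ is lc. Theorem~\ref{thm:descent} provides a $\delta$-plt blow-up of $x\in X$ with $\delta$ depending only on $n$ and $r$. The result follows from Theorems~\ref{thm:HLQ} and~\ref{thm:XZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\two]
Multiply $W$ and $w$ by $a(n)$, so that $L=\cO_Y(-W)$ is very ample, and put $\fa_j=f_*L^j$. Every element of $\m_x$ vanishes along each $D_i$, so $\m_x^{wj}\subseteq\fa_j$. Kawamata--Viehweg vanishing gives $R^if_*L^j=0$ for $i>0$ and $j\geq0$. Hence, for $m\geq1$ and $j\geq0$,
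\[
\chi(mW,L^j)=h^0(mW,L^j)=\dim_\CC\fa_j/\fa_{j+m}\leq\dim_\CC\cO_X/\m_x^{w(j+m)}.
\]
By part \one\ the embedding dimension is bounded, so the right-hand side is bounded for fixed $j$ and $m$. The Hilbert polynomial of $(mW,L)$ is determined by its values at $j=0,\dots,n-1$. For fixed $m$ it therefore lies in a finite set, and the embeddings by $|L|$ place the schemes $mW$ in finitely many Hilbert schemes.

It remains to choose $M$, for which we use the classical extension argument of Grauert and Hironaka--Rossi~\cite{HR}. The pairs $W\subset2W$, polarised by $L$, form a bounded family, and $\Omega_Y|_W\cong\Omega_{2W}|_W$. Serre vanishing on a stratification of the parameter space gives a bounded $M\geq2$ such that
\begin{equation}
\label{eqn:Serre}
H^1(W,T_Y|_W\otimes L^j)=0\qquad\text{for all }j\geq M.
\end{equation}
Let $Y^\dagger\to X^\dagger$ be another member of $\cS(n,r)$, with divisor $W^\dagger$, and suppose that $MW\cong MW^\dagger$. For $m\leq M$, the subscheme $mW$ is determined by its lengths at the generic points of $MW$ and the absence of embedded components. The isomorphism therefore identifies $W\subset2W$ with $W^\dagger\subset2W^\dagger$, and $T_Y|_W$ with $T_{Y^\dagger}|_{W^\dagger}$.

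Since $Y^\dagger$ is smooth, the obstruction to extending the resulting morphism $jW\to Y^\dagger$ to $(j+1)W$ lies in the group \eqref{eqn:Serre}. Starting from $j=M$, we obtain a morphism between the formal completions of $Y$ and $Y^\dagger$ along $W$ and $W^\dagger$. It induces isomorphisms on these divisors and on their conormal bundles, so it is an isomorphism. The theorem on formal functions shows that the complete local rings of the two singularities are isomorphic, and then so are the analytic germs by Artin approximation~\cite{Artin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\three]
Every curve in $f^{-1}(x)$ has negative intersection with $W$, so this connected fibre is the support of $W$. A bounded family of complex projective schemes has finitely many homeomorphism types. The bundle $\Omega_Y|_W$ is determined by $2W$, and so is the line bundle $\cO_Y(-D_j)|_W$, which is the restriction to $W$ of the ideal of $D_j$ in $2W$. After a stratification and finite base change of the parameter space, the components $D_i$ and these bundles vary in flat families. Their intersection numbers are constant on each of finitely many strata.
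\end{proof}

\begin{remark}
\label{rem:nonisolated}
In the proof of part \one, we used that the singularity is isolated only to find $B$. Suppose that $X$ has arbitrary singular locus, whose ideal has log canonical threshold at least $1/N$ at $x$. An average of general members of that ideal provides $B$. Thus, if $X$ has a crepant resolution whose $r$ exceptional divisors support an ample divisor, then $\hvol(x,X)$ is bounded below in terms of $n$, $r$ and $N$.
\end{remark}

\subsection{Examples}
The following examples illustrate the scope of Theorem~\ref{thm:main} and the role of its hypotheses.

\begin{example}
For $n\geq3$, let $X\subset\CC^{n+1}$ be the hypersurface $z_0^{n+1}+z_1^n+\dots+z_n^n=0$. The blow-up of the origin is smooth and crepant, so it lies in $\cS(n,1)$. Its exceptional divisor is the projective cone over a Calabi--Yau hypersurface, which is not klt. The plt blow-up from Theorem~\ref{thm:descent} is therefore not crepant in this case.
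\end{example}

\begin{example}
Let $Y$ be a smooth projective variety of dimension $n$ with trivial canonical bundle, and suppose that an extremal contraction of $Y$ sends a prime divisor $D$ to a point. Near that point the contraction lies in $\cS(n,1)$. Hence the divisors $D$ form a bounded family, whether or not they are normal, and the numbers $D^n$ and $c_2(Y)\cdot D^{n-2}$ take finitely many values for each $n$. For $n=3$, explicit results are given in \cite{Gross}.
\end{example}

\begin{example}
Put $m=1+r(n-1)$. The cyclic quotient singularity of type $\frac1m(1,\dots,1,m-n+1)$ is isolated, and it has a projective toric crepant resolution with $r$ exceptional divisors. Its local volume is $n^n/m$. Thus the constant $c$ must depend on $r$ in every dimension.
\end{example}

\begin{example}
\label{exa:small}
For $m\geq2$, the isolated threefold singularity $z_1z_2=z_3^m-z_4^m$ has a projective crepant resolution whose exceptional locus is a chain of $m-1$ curves. An upper bound on the number of exceptional divisors is therefore not enough without some further hypothesis.
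\end{example}

\section{Consequences for the McKay correspondence}

\subsection{Bounding the quiver}
For the $G$-Hilbert scheme of a finite subgroup of $\SL(3,\CC)$, and for the moduli spaces of a consistent dimer model, the tautological bundle is a tilting bundle \cite{BKR,IU}. The simple modules over its endomorphism algebra that are supported at the vertex $x$ of the cone are indexed by the vertices of the quiver. We now bound the number of such modules for any tilting bundle on a member of $\cS(n,r)$.

\begin{proof}[Proof of Corollary~\ref{cor:McKay}]
After base change to $\widehat\cO_{X,x}$, the algebra $\End(T)$ is semiperfect. Its simple modules $S_1,\dots,S_k$ correspond to the non-isomorphic indecomposable summands $T_1,\dots,T_k$ of $T$. The tilting equivalence sends $S_j$ to a complex $\mathcal E_j$ supported on $F=f^{-1}(x)$, and $\chi(T_i,\mathcal E_j)=\delta_{ij}$. The class of $\mathcal E_j$ is an integer combination of classes of coherent sheaves on $F$. By the Riemann--Roch theorem for singular varieties~\cite{BFM}, the number $\chi(T_i,\mathcal E_j)$ is a linear function of $\ch(T_i|_F)\in H^*(F,\QQ)$. These $k$ Chern characters are therefore linearly independent, and $\dim H^*(F,\QQ)$ is bounded by Theorem~\ref{thm:main}\three.
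\end{proof}

\subsection{Open questions}
\label{sec:open}
Hensley's theorem requires neither an isolated singularity nor a smooth crepant model. This suggests the following common generalisation of his result and Theorem~\ref{thm:main}\one.

\begin{conjecture}
\label{conj:Hensley}
For $n\geq2$ and $r\geq1$, the local volumes of the $n$-dimensional Gorenstein canonical singularities $x\in X$ with exactly $r$ crepant divisors centred at $x$ are bounded away from zero.
\end{conjecture}

Our argument uses smoothness of $Y$ to make the divisors $D_i$ Cartier, and again in Proposition~\ref{prop:local}. To extend it to Conjecture~\ref{conj:Hensley}, one would have to control the singularities that remain once the crepant divisors over $x$ have been extracted.

In Example~\ref{exa:small} there are no exceptional divisors, but the second Betti number of the fibre grows with $m$. We expect that this is the only way in which crepant resolutions can be unbounded.

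\begin{conjecture}
If $f\colon Y\to X$ is a crepant resolution of dimension $n$, then $\hvol(x,X)$ has a positive lower bound depending only on $n$ and the second Betti number of $f^{-1}(x)$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Artin} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem{BFM} P.~Baum, W.~Fulton and R.~MacPherson, \emph{Riemann--Roch for singular varieties}, Publ. Math. IH\'ES \textbf{45} (1975), 101--145.

\bibitem{Birkar19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019), 345--463.

\bibitem{Birkar21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

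\bibitem{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001), 535--554.

\bibitem{Broomhead} N.~Broomhead, \emph{Dimer models and Calabi--Yau algebras}, Mem. Amer. Math. Soc. \textbf{215} (2012), no.~1011.

\bibitem{CHT} A.~Craw, L.~Heuberger and J.~Tapia Amador, \emph{Combinatorial Reid's recipe for consistent dimer models}, \'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021), Art.~4.

\bibitem{dFEM10} T.~de Fernex, L.~Ein and M.~Musta\c t\u a, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. \textbf{152} (2010), 93--114.

\bibitem{dFEM11} T.~de Fernex, L.~Ein and M.~Musta\c t\u a, \emph{Log canonical thresholds on varieties with bounded singularities}, in: Classification of algebraic varieties, Eur. Math. Soc., 2011, 221--257.

\bibitem{Fujino09} O.~Fujino, \emph{Effective base point free theorem for log canonical pairs---Koll\'ar type theorem}, Tohoku Math. J. \textbf{61} (2009), 475--481.

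\bibitem{Fujino11} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem{Gross} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997), 187--220.

\bibitem{HLM} J.~Han, J.~Liu and J.~Moraga, \emph{Bounded deformations of $(\epsilon,\delta)$-log canonical singularities}, J. Math. Sci. Univ. Tokyo \textbf{27} (2020), 1--28.

\bibitem{HLQ} J.~Han, Y.~Liu and L.~Qi, \emph{ACC for local volumes and boundedness of singularities}, J. Algebraic Geom. \textbf{32} (2023), 519--583; arXiv:2011.06509.

\bibitem{Hensley} D.~Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. \textbf{105} (1983), 183--191.

\bibitem{HR} H.~Hironaka and H.~Rossi, \emph{On the equivalence of imbeddings of exceptional complex spaces}, Math. Ann. \textbf{156} (1964), 313--333.

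\bibitem{IU} A.~Ishii and K.~Ueda, \emph{Dimer models and the special McKay correspondence}, Geom. Topol. \textbf{19} (2015), 3405--3466.

\bibitem{JKKV} P.~Jefferson, S.~Katz, H.-C.~Kim and C.~Vafa, \emph{On geometric classification of 5d SCFTs}, arXiv:1801.04036.

\bibitem{Kawakita} M.~Kawakita, \emph{On equivalent conjectures for minimal log discrepancies on smooth threefolds}, J. Algebraic Geom. \textbf{30} (2021), 97--149; arXiv:1803.02539.

\bibitem{Kollar} J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993), 595--605.

\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{LZ} J.~Lagarias and G.~Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991), 1022--1035.

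\bibitem{Li} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018), 491--513.

\bibitem{Liu} Y.~Liu, \emph{Optimal bounds for local volumes of threefold singularities}, arXiv:2512.05429.

\bibitem{MN} M.~Musta\c t\u a and Y.~Nakamura, \emph{A boundedness conjecture for minimal log discrepancies on a fixed germ}, arXiv:1502.00837.

\bibitem{Reid80} M.~Reid, \emph{Canonical 3-folds}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, 273--310.

\bibitem{Reid94} M.~Reid, \emph{Nonnormal del Pezzo surfaces}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994), 695--727.

\bibitem{Reid97} M.~Reid, \emph{McKay correspondence}, arXiv:alg-geom/9702016.

\bibitem{Scott} P.~R.~Scott, \emph{On convex lattice polygons}, Bull. Austral. Math. Soc. \textbf{15} (1976), 395--399.

\bibitem{Wang} Y.-N.~Wang, \emph{From 5d Coulomb branch to isolated singularities: rank two and three SCFTs}, arXiv:2612.06085.

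\bibitem{Xu14} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. \textbf{150} (2014), 409--414.

\bibitem{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020), 1003--1030.

\bibitem{XZ21} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem{XZ24} C.~Xu and Z.~Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\bibitem{Zhuang} Z.~Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components}, arXiv:2202.06455.

\end{thebibliography}

\end{document}
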